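\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}

\DeclareMathOperator{\ogw}{OGW}
\DeclareMathOperator{\spa}{Span}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Abundance of real rational curves in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

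\begin{abstract}
We prove that real rational curves through real points are abundant in projective spaces of all dimensions. Suppose that finitely many rational curves of degree $d$ pass through $k$ general points of $\CP^n$. If the points are real and their distribution is close to one with a positive density on a connected open set, then at least $c^kk!$ of the curves are real. Up to an exponential factor, this is the number of complex curves. The bound holds for all generic well-spaced configurations, and for independent random points it fails with exponentially small probability. Bounds of this size were known in dimension $2$, and in odd degree in dimension $3$, from Welschinger's invariants. Our proof uses no invariant. It glues arbitrarily long chains of curves with estimates independent of the length. We also show that the Solomon--Tukachinsky invariants of $(\CP^n,\RP^n)$ with boundary point constraints are averages of signed counts of real curves, so they bound the expected number of real curves from below.
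\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $n\ge2$, and let $d,k$ be such that a finite number $N_d$ of rational curves of degree $d$ pass through $k$ general points of $\CP^n$. When the points are real, the number of real curves among these depends on the position of the points. For $n=2,3$, Welschinger~\cite{W1,W2} found signed counts that do not, and which are therefore lower bounds. The bounds turned out to be very large. Their logarithm is asymptotic to $\log N_d$ for $n=2$, by Itenberg--Kharlamov--Shustin~\cite{IKS} and Mikhalkin~\cite{Mi}, and for $n=3$ and $d$ odd, by Brugall\'e--Mikhalkin~\cite{BM}. This phenomenon is known as abundance.

In the remaining cases this method stops. For $n=3$ and $d$ even the signed count vanishes, and Koll\'ar~\cite{Ko} found generic real configurations that lie on no real curve at all; see also~\cite{BG}. For odd $n>3$, Solomon--Tukachinsky~\cite{ST1,ST2} defined open Gromov--Witten invariants with real point constraints, computed them from the open WDVV equations, and found that they are non-trivial. However, these invariants are defined with bounding chains, which add correction terms to the count of curves. So they have not said how many real curves there are.

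We prove abundance in every dimension and in all large degrees, for all configurations that are spread out over a connected open set. The number of real curves is then at least $c^kk!$, while $N_d\le C^kk!$. See Theorem~\ref{thm:main}. In particular, the configurations with few real curves, such as those of Koll\'ar, have exponentially small measure. See Corollary~\ref{cor:random}. We also find the enumerative meaning of the invariants of Solomon--Tukachinsky with point constraints: each is twice the average, over all real configurations, of a signed count of real curves. See Theorem~\ref{thm:mean}.

The proof of abundance has two parts. First, we write down a periodic chain of rational curves, in which lines alternate with copies of one monomial curve. The lines are placed so that smoothing a node does not affect, to first order, the incidence conditions beyond the adjacent components. As a result, the marked points of the chain can all be moved independently by a distance that does not depend on the length of the chain, and a real curve still passes through them. See Proposition~\ref{prop:glue}. Second, we distribute the points of a given configuration along such a chain, allowing the chain to drift slowly under the projective group. Most points are placed using the Lebesgue density theorem, and the rest by an exchange argument. Since the tolerance is independent of $k$, each point can be exchanged with a positive proportion of the others. This produces $c^kk!$ different curves.

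Several ingredients are adapted from elsewhere. The formula for smoothing a chain is a one-variable form of Viro's patchworking~\cite{Vi}. Normal bundles of monomial curves go back to Sacchiero~\cite{Sa}. Gluing many pieces with supremum norm estimates is familiar from the theory of mean dimension~\cite{Gr,Ts}. The exchange argument is an instance of the absorbing method of R\"odl--Ruci\'nski--Szemer\'edi~\cite{RRS}. Invariant forms on $\RP^n$ were used in open Gromov--Witten theory by Netser Zernik~\cite{NZ}. Random real enumerative problems for linear subspaces are studied in~\cite{BLLP,BL}. In odd dimensions, the invariants of Georgieva and Georgieva--Zinger~\cite{Ge,GZ} give lower bounds when all constraints come in conjugate pairs. The invariants of~\cite{ST1} have been interpreted through linking numbers~\cite{Ch}, related to mirror symmetry~\cite{SS}, and extended~\cite{HH,KS}. For real points in dimension $n>3$, the floor diagrams of~\cite{BM} produce real curves through special configurations. Apart from what follows from the parity of $N_d$, we know of no earlier lower bound in these dimensions for configurations that are not special.

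\subsection{Background}
\subsubsection{The enumerative problem}
We call a pair $(d,k)$ of positive integers \textbf{admissible} if
\[
(n-1)k=(n+1)d+n-3.
\]
For such a pair, $N_d$ denotes the number of irreducible rational curves of degree $d$ through $k$ general points of $\CP^n$.

\begin{dfn}\label{dfn:generic}
A configuration $p=(p_1,\ldots,p_k)$ of distinct points is \textbf{generic} if the following hold.
\begin{enumerate}
\item\label{it:g1} Any connected union of rational curves of total degree at most $d$ that contains $p$ is an irreducible curve of degree $d$.
\item\label{it:g2} There are exactly $N_d$ such curves, and each $p_i$ has a single preimage in the normalization of each of them.
\end{enumerate}
For generic $p\in(\RP^n)^k$, let $R_d(p)$ be the number of these curves that are real.
\end{dfn}

By Lemma~\ref{lm:generic}, these conditions hold on a non-empty Zariski open set.

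\subsubsection{Distributions of points}
The empirical measure of $p$ is $\mu_p=\frac1k\sum_i\delta_{p_i}$. Measures on $\RP^n$ are given the weak topology. We call a probability measure $\mu$ on $\RP^n$ \textbf{diffuse} if there is a connected open subset $U$ of an affine chart $\R^n\subset\RP^n$ such that $\mu(U)=1$ and $\mu$ has a density that is positive almost everywhere on $U$. Examples are the $\SO(n+1)$-invariant measure, a non-degenerate Gaussian measure, and the uniform measure on a cube.

\subsubsection{Open Gromov--Witten invariants}\label{sssec:ogw}
Let $n$ be odd, and fix a relative spin structure on $(\CP^n,\RP^n)$. We use the notation of~\cite{ST2}, with theorem numbers from its arXiv version of August 2022. Thus $\M_{k,0}(d)$ is the oriented moduli space of stable disks of degree $d$ with $k$ cyclically ordered boundary points, and $\ogw_{d,k}$ is the invariant with $k$ boundary constraints and no interior constraints. For $(d,k)$ admissible, the evaluation map
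\[
evb:\M_{k,0}(d)\longrightarrow(\RP^n)^k
\]
is a map between spaces of the same dimension.

A real curve $C$ through a generic real configuration $p$ has a normalization made of two disks of degree $d$. Each disk becomes a point of $\M_{k,0}(d)$ when we mark the points of $p$ in their order along its boundary, beginning with $p_1$. For almost every $p$, the map $evb$ is a local diffeomorphism at all such points, so each disk has a sign. Let $w(C)\in\{-1,0,1\}$ be the mean of the two signs, and put
\[
w_d(p)=\sum_Cw(C),\qquad\text{so that}\qquad |w_d(p)|\le R_d(p).
\]

\subsection{Results}
\subsubsection{Abundance}
\begin{thm}\label{thm:main}
Let $n\ge2$ and let $\mu$ be a diffuse measure on $\RP^n$. There exist $c>0$, an integer $k_*$, and a neighborhood $\N$ of $\mu$ with the following property. If $(d,k)$ is admissible, $k\ge k_*$, and $p\in(\RP^n)^k$ is generic with $\mu_p\in\N$, then
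\[
c^k\,k!\;\le\;R_d(p)\;\le\;N_d\;\le\;(ne)^k\,k!.
\]
\end{thm}

The hypothesis concerns the distribution of the points at one fixed scale. Since $\N$ is a neighborhood, a fixed small proportion of the points may be placed anywhere.

\subsubsection{Random and well-spaced configurations}
\begin{cor}\label{cor:random}
Let $p_1,p_2,\ldots$ be independent random points with a diffuse law. There exist $a,c>0$ such that for all large admissible $(d,k)$,
\[
\operatorname{Prob}\big(R_d(p_1,\ldots,p_k)<c^kk!\big)\le e^{-ak}.
\]
Almost surely, $\log R_d$ and $\log N_d$ are both equal to $\frac{n+1}{n-1}\,d\log d+O(d)$.
\end{cor}

This applies in particular to even degrees in $\RP^3$, where the Welschinger invariants vanish. The next statement involves no measure. Give $\RP^n$ the round metric. Call $p$ \textbf{$a$-spaced} if its points are at distance at least $ak^{-1/n}$ from each other, and every point of $\RP^n$ is within distance $a^{-1}k^{-1/n}$ of one of them.

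\begin{cor}\label{cor:spaced}
For every $a>0$ there is $c>0$ such that $R_d(p)\ge c^kk!$ for all large admissible $(d,k)$ and all generic $a$-spaced configurations $p$.
\end{cor}

\subsubsection{Open Gromov--Witten invariants as averages}
Let $\bar b$ be the $\SO(n+1)$-invariant $n$-form on $\RP^n$ with integral $1$. Let $dp$ be the corresponding probability measure on $(\RP^n)^k$.

\begin{thm}\label{thm:mean}
Let $n\ge3$ be odd and $W=\widehat H^*(\CP^n,\RP^n;\R)$.
\begin{enumerate}
\item\label{it:bc} If $\gamma_W$ represents $\Gamma_W$ by $\SO(n+1)$-invariant forms, then $(\gamma_W,s\bar b)$ is a bounding pair, and $s\bar b$ is point-like.
\item\label{it:mean} For admissible $(d,k)$, with a sign that depends only on $n$ and $k$,
\[
\ogw_{d,k}=\pm2\int_{(\RP^n)^k}w_d(p)\,dp.
\]
In particular, $\int R_d(p)\,dp\ge\frac12|\ogw_{d,k}|$.
\end{enumerate}
\end{thm}

Thus the recursion of~\cite[Theorem 10]{ST2} gives explicit lower bounds for the expected number of real curves. The following values come from Table~1 of~\cite{ST2}.
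\[
\begin{array}{c|c|c|r}
n&d&k&\text{lower bound for }\int R_d\,dp\\ \hline
5&9&14&987\\
5&13&20&21390705\\
7&13&18&17749\\
9&17&22&293667
\end{array}
\]

\subsubsection{Scope}
Unlike Welschinger's bounds, Theorem~\ref{thm:main} does not apply to every generic configuration. By Koll\'ar's examples, which lie near an elliptic curve, no statement covering all degrees can do so for $n=3$. We do not decide whether every generic configuration is abundant when $n>3$. The constant $c$ is not computed, and Theorem~\ref{thm:mean} controls only the mean of $w_d$. The proofs of the two theorems are independent.

\section{Background}
Throughout, $V=\R^{n+1}$, and $[v]\in\RP^n$ denotes the point given by $0\neq v\in V$.

\subsection{The complex count}
\begin{lm}\label{lm:generic}
The generic configurations contain a non-empty Zariski open set.
\end{lm}
\begin{proof}
The space $\overline{\M}_{0,k}(\CP^n,d)$ is irreducible of dimension $nk$; see~\cite{FP}. So the image of a proper closed subset under evaluation is a proper closed subset of $(\CP^n)^k$. If a union of curves violates Definition~\ref{dfn:generic}\ref{it:g1}, we can attach lines to it to obtain a stable map of degree $d$ through $p$ with reducible domain. Such maps form a proper closed subset. The maps for which the image of some marked point has a second preimage are also contained in a proper closed subset. Finally, the number of preimages of $p$ is constant on a Zariski open set.
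\end{proof}

\begin{lm}\label{lm:upper}
For $k\ge3$ we have $N_d\le(ne)^kk!$.
\end{lm}
\begin{proof}
Consider $(n+1)$-tuples $P$ of binary forms of degree $d$, up to scale, together with points $t_4,\ldots,t_k\in\CP^1$. Fix three distinct points $t_1,t_2,t_3$. The condition that $P(t_i)$ lie on the line $p_i\subset\C^{n+1}$ consists of $n$ equations, of degree $1$ in $P$ and degree $d$ in $t_i$. There are $nk$ equations on a product of projective spaces of dimension $nk$. For generic $p$, each of the $N_d$ curves gives an isolated solution. By B\'ezout's theorem for such products~\cite[Section 12.2]{Fu}, the number of isolated solutions is at most $(nd)^{k-3}$. Since $d\le k$ and $k^k\le e^kk!$, the lemma follows.
\end{proof}

\subsection{Polynomial curves}
For a polynomial $P$ of degree $m$ with values in $V$, write
\[
T_tP=\spa\big(P(t),P'(t)\big),\qquad P^\sharp=m\,tP-t^2P'.
\]
The polynomials $P'$ and $P^\sharp$ are infinitesimal reparametrizations, and their values at $t$ lie in $T_tP$. We shall use the following two facts.
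\begin{enumerate}[label=(R\arabic*)]
\item\label{it:r1} The coefficient of $t^m$ in $P'$ is zero, and its constant coefficient is the coefficient of $t$ in $P$.
\item\label{it:r2} The polynomial $P^\sharp$ has degree at most $m$ and zero constant coefficient. Its coefficient of $t^m$ is the coefficient of $t^{m-1}$ in $P$.
\end{enumerate}

\begin{lm}\label{lm:regular}
Let $(d_0,k_0)$ be admissible with $d_0\ge n$. There exist a polynomial $B$ of degree $d_0$ with values in $V$ and distinct positive numbers $t_1,\ldots,t_{k_0}$ such that
\begin{enumerate}
\item the vectors $B(0)$ and $B(t_r)$ are non-zero, and the two top coefficients of $B$ are linearly independent;
\item\label{it:reg} evaluation maps the $V$-valued polynomials of degree at most $d_0$ onto $\bigoplus_rV/T_{t_r}B$.
\end{enumerate}
\end{lm}
\begin{proof}
Over $\C$, a rational curve of degree $d_0\ge n$ passes through $k_0$ general points of $\CP^n$ whenever $(n-1)k_0\le(n+1)d_0+n-3$. This follows from Sacchiero's theorem~\cite{Sa}, and it is the genus zero case of~\cite[Corollary 1.4]{ALY}. So the polynomial map
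\[
\big(B,(t_r),(\lambda_r)\big)\longmapsto\big(\lambda_rB(t_r)\big)_r\in(\C^{n+1})^{k_0}
\]
is dominant, and its differential is onto on a non-empty Zariski open set. Where all $\lambda_r\ne0$, this is condition~\ref{it:reg}. The other conditions are also Zariski open and non-empty. The real points with $t_r>0$ are Zariski dense.
\end{proof}

\section{Chains}

\subsection{Smoothing a chain}
Let $0=a_0<a_1<\cdots<a_{\ell+1}=d$ be integers. Given $c_0,\ldots,c_d\in V$ and $\eps_1,\ldots,\eps_\ell\in\R$, define for $0\le i\le\ell$
\begin{equation}\label{eq:Phi}
\Phi_i(t)=\sum_{a=0}^d\omega_i(a)\,c_a\,t^{a-a_i},\qquad
\omega_i(a)=\prod_{j\le i}\eps_j^{(a_j-a)_+}\prod_{j>i}\eps_j^{(a-a_j)_+}.
\end{equation}
Here $x_+=\max(x,0)$ and $0^0=1$. When $\eps=0$, the polynomial $\Phi_i$ has coefficients $c_{a_i},\ldots,c_{a_{i+1}}$, and we have a chain of curves meeting at the points $[c_{a_i}]$. If $\eps_i\ne0$, then $\omega_{i-1}(a)=\eps_i^{a-a_i}\omega_i(a)$, so
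\begin{equation}\label{eq:overlap}
\Phi_{i-1}(t)=t^{a_i-a_{i-1}}\,\Phi_i(\eps_it).
\end{equation}

\begin{lm}\label{lm:smooth}
Let $(d,k)$ be admissible and let $p\in(\RP^n)^k$ be generic. Suppose $c_{a_i}\ne0$ for $0\le i\le\ell+1$. Suppose each point of $p$ has the form $[\Phi_i(t)]$ for some $i$ and some real $t\ne0$, and each $i$ occurs for at least two points. Then all $\eps_i$ are non-zero, and $\Phi_0$ is a birational parametrization of a real curve of degree $d$ through $p$. The point $[\Phi_i(t)]$ has parameter $t/(\eps_1\cdots\eps_i)$.
\end{lm}
\begin{proof}
Cut the interval $[0,d]$ at those $a_i$ for which $\eps_i=0$. Let $[a_i,a_{i'}]$ be one of the pieces. Then $\Phi_i$ is a polynomial of degree $a_{i'}-a_i$, whose bottom and top coefficients are non-zero multiples of $c_{a_i}$ and $c_{a_{i'}}$. By~\eqref{eq:overlap}, the Laurent polynomials $\Phi_i,\ldots,\Phi_{i'-1}$ parametrize the same set. It contains two distinct points of $p$, so it is a rational curve. Its degree is at most $a_{i'}-a_i$, and it contains $[c_{a_i}]$ and $[c_{a_{i'}}]$. The union of these curves is connected and contains $p$. By Definition~\ref{dfn:generic}\ref{it:g1}, there is only one piece and its image has degree $d$. The last assertion follows from~\eqref{eq:overlap}.
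\end{proof}

\subsection{Links}
Fix a basis $e_0,\ldots,e_n$ of $V$. Put
\[
D=3n-4,\qquad m_0=0,\qquad m_j=3j-2\quad(1\le j\le n-1),\qquad m_n=D,
\]
and define
\[
A(t)=\sum_{j=0}^nt^{m_j}e_j,\qquad \Lambda(t)=e_n+te_0.
\]
Note that $m_1=1$ and $m_{n-1}=D-1$. Let $h\in\GL(V)$ exchange $e_1$ and $e_{n-1}$ and fix the other basis vectors. We call $A$ and $hA$ \textbf{links}.

Let $E$ be the space of Laurent polynomials $Q=\sum_{a=-1}^{D+1}Q_at^a$ with values in $V$ such that
\[
Q_{-1},Q_0\in\R e_n,\qquad Q_D,Q_{D+1}\in\R e_0.
\]
Write $Q_{-1}=\alpha(Q)e_n$ and $Q_{D+1}=\alpha'(Q)e_0$.

\begin{lm}\label{lm:link}
For distinct non-zero real numbers $t_1,\ldots,t_{3n+1}$, the evaluation map
\[
E\longrightarrow\bigoplus_rV/T_{t_r}A
\]
is an isomorphism. The same holds with $hA$ in place of $A$.
\end{lm}
\begin{proof}
Since $hE=E$, it is enough to treat $A$. Both spaces have dimension $(n-1)(3n+1)$, so we prove injectivity. Write $Q=\sum_jt^{m_j}f_j(t)e_j$. The exponents of the Laurent polynomial $f_j$ lie in
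\[
[1,\,3n-3]\ \ (j=0),\qquad[3-3j,\,3n-3j-3]\ \ (0<j<n),\qquad[3-3n,\,-1]\ \ (j=n).
\]
The condition $Q(t_r)\in T_{t_r}A$ says that $f_j(t_r)$ is an affine function of $m_j$. If $Q$ is in the kernel, then for $0<j<n$ the Laurent polynomial
\[
(m_{j+1}-m_j)f_{j-1}-(m_{j+1}-m_{j-1})f_j+(m_j-m_{j-1})f_{j+1}
\]
therefore vanishes at every $t_r$. Its exponents lie in $[-3j,3n-3j]$, and it has $3n+1$ non-zero roots. So it is zero. Hence $f_j=f_0+m_j(f_1-f_0)$ for all $j$.

Now $f_0$ and $f_1$ have no negative exponents, while $f_n$ has only negative exponents. So $f_n=0$. Likewise, $f_0$ is a linear combination of $f_{n-1}$ and $f_n$, which have no positive exponents. So $f_0=0$. Then $Df_1=f_n=0$, and $Q=0$.
\end{proof}

\subsection{Roots}
A chain will begin with a curve that adjusts its degree modulo $6(n-1)$.

\begin{lm}\label{lm:root}
The polynomial $B$ of Lemma~\ref{lm:regular} can be chosen so that its coefficients of $t^{d_0-1}$ and $t^{d_0}$ are $e_n$ and $e_0$, and so that there is a polynomial $Z$ of degree at most $d_0$ with the following properties.
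\begin{enumerate}
\item\label{it:Z} For every $r$, we have $Z(t_r)+t_r^{d_0+1}e_1\in T_{t_r}B$.
\item\label{it:pert} The coefficient of $t^{d_0}$ in $Z$ has the form $ze_1+z^\perp$, with $z\in\R$ and $z^\perp\in V$, where the map
\[
E\longrightarrow\bigoplus_{t=1}^{3n+1}V/T_tA,\qquad Q\longmapsto\big(Q(t)+\alpha(Q)z^\perp\big)_t,
\]
is an isomorphism.
\end{enumerate}
\end{lm}
\begin{proof}
A linear change of $V$ normalizes the top coefficients of $B$. By Lemma~\ref{lm:regular}\ref{it:reg}, there is $Z$ satisfying~\ref{it:Z}. The coefficients of $t^{d_0}$ in $B$ and $B^\sharp$ are $e_0$ and $e_n$. After subtracting multiples of these two polynomials, the top coefficient of $Z$ is $ze_1+z^\perp$ with $z^\perp\in\spa(e_2,\ldots,e_{n-1})$. Apply to $B$ and $Z$ the linear map that fixes $e_0,e_1,e_n$ and multiplies the other basis vectors by $\eta>0$. This preserves everything said so far and multiplies $z^\perp$ by $\eta$. For small $\eta$, property~\ref{it:pert} follows from Lemma~\ref{lm:link}.
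\end{proof}

For each admissible $(d_0,k_0)$ with $n\le d_0<n+6(n-1)$, fix such a polynomial $B$ with its parameters $t_r$. We call these finitely many choices \textbf{roots}.

\subsection{The model}\label{ssec:model}
A \textbf{unit} is the sequence of four polynomials $A,\Lambda,hA,\Lambda$, with marked parameters that we call \textbf{slots}. In an \textbf{ordinary} unit, the slots are $t=1,\ldots,3n+1$ on each link and $t=1,2$ on each line. So a unit has degree $6(n-1)$, and the number of its slots is
\[
K=6(n+1).
\]
The slots of a root are its parameters $t_r$. A slot $t$ on a polynomial $P$ has the \textbf{model vector} $P(t)$. Let $y_1=A(1),y_2,\ldots,y_K$ be the model vectors of an ordinary unit. Let $Y$ be the finite set consisting of these and of the model vectors of all roots. Fix $t_*>0$ such that, for $y_*=A(t_*)$, the point $[y_*]$ differs from $[y]$ for all $y\in Y$. A \textbf{special} unit is obtained from an ordinary one by moving the first slot from $t=1$ to $t=t_*$.

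A \textbf{chain} consists of a root followed by $m\ge1$ units, the first of which is ordinary. It has degree $d=d_0+6(n-1)m$ and $k=k_0+Km$ slots, and $(d,k)$ is admissible. Its components are
\[
P_0,\ldots,P_\ell\;=\;B,\ A,\ \Lambda,\ hA,\ \Lambda,\ A,\ \Lambda,\ \ldots,\ hA,\ \Lambda,\qquad \ell=4m.
\]
The top coefficient of each component is the bottom coefficient of the next. So the components are the polynomials~\eqref{eq:Phi} at $\eps=0$ for a single sequence $c^0_0,\ldots,c^0_d$. This sequence has two properties on which everything rests.
\begin{enumerate}[label=(M\arabic*)]
\item\label{it:m1} The coefficient just before a link is $e_n$, and the one just after it is $e_0$.
\item\label{it:m2} If $P_i$ is a line, the coefficients just before and just after it are the same vector $v_i$. It is $e_{n-1}$ if $P_{i-1}=A$, and $e_1$ if $P_{i-1}=hA$. (The last line has no coefficient after it.)
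\end{enumerate}
For a slot $r$ of a chain, write $i(r)$ for its component, $t^0_r$ for its parameter, and $\hat y_r$ for its model vector. Write $j(r)\in\{0,\ldots,m\}$ for the number of its unit, the root having number $0$.

\subsection{The linearized problem}
Let $X=\big((c_a),(\eps_i),(t_r),(\lambda_r)\big)$ and $X^0=\big((c^0_a),0,(t^0_r),(1)\big)$. Define
\[
F(X)=\big(\lambda_r\Phi_{i(r)}(t_r)\big)_r\in V^k,
\]
so that $F(X^0)=(\hat y_r)_r$. Fix a norm on $V$, and give all products the maximum norm.

\begin{prop}\label{prop:linear}
The derivative $dF(X^0)$ has a right inverse whose norm is bounded by a constant independent of the chain.
\end{prop}
\begin{proof}
Let $\xi_a$ and $\zeta_i$ be the variations of $c_a$ and $\eps_i$. By~\eqref{eq:Phi}, the variation of $\Phi_i$ is
\[
L_i(t)=\zeta_i\,c^0_{a_i-1}\,t^{-1}+\sum_{a=a_i}^{a_{i+1}}\xi_a\,t^{a-a_i}+\zeta_{i+1}\,c^0_{a_{i+1}+1}\,t^{a_{i+1}-a_i+1},
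\]
where the first term is absent for $i=0$ and the last for $i=\ell$. The variations of $t_r$ and $\lambda_r$ add an arbitrary vector of $T_r=T_{t^0_r}P_{i(r)}$ to the $r$th entry of $dF$ and do not affect the other entries. So, given vectors $x_r\in V$, we must solve
\begin{equation}\label{eq:lin}
L_{i(r)}(t^0_r)\equiv x_r\pmod{T_r}
\end{equation}
for all slots $r$. We do this in three steps.

\emph{Step 1.} Take $\zeta=0$. Choose the variations of the coefficients of the root and of the lines so that~\eqref{eq:lin} holds at their slots. For the root this is possible by Lemma~\ref{lm:regular}\ref{it:reg}. For a line it is linear interpolation at $t=1,2$. These components have no coefficients in common. Set the remaining $\xi_a$ equal to zero.

\emph{Step 2.} Let $P_i$ be a link with $i>1$. By Lemma~\ref{lm:link}, there is $Q\in E$ such that $L_i+Q$ satisfies~\eqref{eq:lin} at the slots of $P_i$. By~\ref{it:m1}, we can add $Q$ to $L_i$ by adding $Q_a$ to $\xi_{a_i+a}$ for $0\le a\le D$ and setting $\zeta_i=\alpha(Q)$ and $\zeta_{i+1}=\alpha'(Q)$. Different links have no coefficients and no nodes in common.

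For the first link we also correct the root. Given $Q\in E$, write $Q_0=\gamma e_n$ and $\alpha=\alpha(Q)$. Set $\zeta_1=\alpha$ and $\zeta_2=\alpha'(Q)$, and add
\[
\gamma B^\sharp+\alpha\big(Z+t^{d_0+1}e_1\big)\ \text{ to }L_0,\qquad Q+\alpha\big(zA'+z^\perp\big)\ \text{ to }L_1.
\]
This is consistent, because by~\ref{it:r1} and~\ref{it:r2} both expressions add $\gamma e_n+\alpha(ze_1+z^\perp)$ to the shared variable $\xi_{d_0}$. By Lemma~\ref{lm:root}\ref{it:Z}, equation~\eqref{eq:lin} continues to hold on the root. By Lemma~\ref{lm:root}\ref{it:pert}, we can choose $Q$ so that it holds on the first link.

\emph{Step 3.} Let $P_i$ be a line. At its slots, $T_r=\spa(e_0,e_n)$. Step~2 changed $\xi_{a_i}$ and $\xi_{a_i+1}$ by vectors in this plane. So, by~\ref{it:m2}, the only error in~\eqref{eq:lin} on $P_i$ comes from the term
\[
(\zeta_it^{-1}+\zeta_{i+1}t^2)\,v_i,
\]
where $\zeta_{\ell+1}=0$. Choose $\sigma,\sigma'\in\R$ so that adding $(\sigma+\sigma't)v_i$ to $L_i$ cancels this term at $t=1,2$. At the same time, add $\sigma P_{i-1}^\sharp$ to $L_{i-1}$ and, if $i<\ell$, add $\sigma'P'_{i+1}$ to $L_{i+1}$. By~\ref{it:r1}, \ref{it:r2} and~\ref{it:m2}, these additions agree on the shared variables and do not change the variables at the far ends of the two links. They take values in $T_r$ at the slots of the links. So~\eqref{eq:lin} now holds at all slots.

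Each step is linear and computes every variable from data on the same or adjacent components, using one of finitely many linear maps. The bound follows.
\end{proof}

\subsection{Gluing}
We call elements of $\GL(V)$ \textbf{frames}. For $\delta>0$, a frame $g$, and $y\in Y\cup\{y_*\}$, define the \textbf{box}
\[
O(g,y)=\{[gx]\;:\;|x-y|<\delta\}\subset\RP^n.
\]
We always take $\delta<|y|$. So the box is an open neighborhood of $[gy]$.

\begin{prop}\label{prop:glue}
There is $\delta>0$ with the following property. Take any chain, of degree $d$ with $k$ slots and $m$ units, and frames $g_0,\ldots,g_m$ with $\|g_{j-1}^{-1}g_j-I\|<\delta$ for all $j$. Let $p$ be a generic real configuration indexed by the slots, such that
\[
p_r\in O(g_{j(r)},\hat y_r)\quad\text{for all }r.
\]
Then there is a real rational curve of degree $d$ through $p$. Moreover, it has a real parametrization that visits the points $p_r$ in one of at most $2^k$ cyclic orders of the slots, and this list of orders depends only on the chain.
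\end{prop}
\begin{proof}
Let $j(a)$ be the number of the first unit containing the coefficient $c_a$, again with $0$ for the root. Put $u_j=g_{j-1}^{-1}g_j$ and define
\[
F_r(X,u)=\lambda_r\sum_{a=0}^d\omega_{i(r)}(a)\,g_{j(r)}^{-1}g_{j(a)}\,c_a\,t_r^{a-a_{i(r)}}.
\]
The matrix $g_j^{-1}g_{j'}$ is a product of $|j-j'|$ of the matrices $u_l^{\pm1}$. So this is a function of $X$ and $u=(u_j)$, and $F(X,I)=F(X)$.

Choose $M\ge2$ such that the parameters of all slots lie in $[2/M,M/2]$. Fix $\rho>0$ less than $M^{-2}/4$, less than half the distance between any two slots on the same component, and less than the norms of the end coefficients of all components. These choices do not depend on the chain. Consider complex $(X,u)$ at distance less than $\rho$ from $(X^0,I)$. If $a$ is at distance $s$ from the interval $[a_{i(r)},a_{i(r)+1}]$, then
\[
|\omega_{i(r)}(a)|\le\rho^s,\qquad\|g_{j(r)}^{-1}g_{j(a)}\|\le2^{s+1},\qquad|t_r^{a-a_{i(r)}}|\le M^{s+d_1},
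\]
where $d_1$ is the largest degree of a component of any chain. Since $2M\rho<1/2$, the holomorphic map $F$ is bounded on this ball by a constant independent of the chain. By the Cauchy estimates on complex lines, its first and second derivatives on the ball of radius $\rho/4$ are bounded by a constant $C_1$ independent of the chain.

Let $S$ be the right inverse from Proposition~\ref{prop:linear}, with $\|S\|\le C_2$. Write $p_r=[g_{j(r)}x_r]$ with $|x_r-\hat y_r|<\delta$, and let $x=(x_r)$. Consider the map of real vector spaces
\[
\Theta(v)=v-F(X^0+Sv,u)+x.
\]
On the ball $|v|\le\rho_1$, for $C_2\rho_1<\rho/4$ and $\delta<\rho/4$, we have
\[
\|d\Theta\|\le C_1C_2(C_2\rho_1+\delta),\qquad|\Theta(0)|\le(C_1+1)\delta.
\]
Choose $\rho_1$ and then $\delta$, independently of the chain, so that these are at most $1/2$ and $\rho_1/2$. Then $\Theta$ is a contraction of the ball. Its fixed point gives a real $X$ with $|X-X^0|<\rho$ and $F(X,u)=x$.

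Form the Laurent polynomials $\Phi_i$ with coefficients $g_{j(a)}c_a$. Then $\lambda_r\Phi_{i(r)}(t_r)=g_{j(r)}x_r\ne0$. By Lemma~\ref{lm:smooth}, we obtain a real curve of degree $d$ through $p$, on which $p_r$ has parameter
\[
\tau_r=t_r/(\eps_1\cdots\eps_{i(r)}).
\]
We have $M^{-1}\le t_r\le M$ and $|\eps_i|<M^{-2}$. So $|\tau_r|$ increases from each component to the next. Within a component, the $|\tau_r|$ are ordered as the $t^0_r$ are. Thus the order of the $\tau_r$ depends only on the chain and the signs of $\eps_1,\ldots,\eps_\ell$. Since $\ell\le k$, the last assertion follows.
\end{proof}

\section{Abundance}
Fix $\delta$ as in Proposition~\ref{prop:glue} and a diffuse measure $\mu$, with its open set $U\subset\R^n$. Every open set that meets $U$ has positive $\mu$-measure.

Write $V=\R\oplus\R^n$, so that the chart containing $U$ consists of the points $[1:x]$. There is a hyperplane through $[y_*]$ that misses the points $[y]$, $y\in Y$. We are free to choose the basis $e_0,\ldots,e_n$, so we may assume that these points lie in the chart, that $y_1=(1,0)$, and that $[y_*]$ is at infinity.

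\subsection{Frames}
Let $S_\eta$ be the frame $(x_0,x)\mapsto(x_0,\eta x)$. It fixes $[y_1]$ and $[y_*]$, and $[S_\eta y]\to[y_1]$ as $\eta\to0$ for every $y\in Y$. Let $\mathcal P$ be the set of frames $\gamma$ of positive determinant such that $\gamma y_1$ is a positive multiple of $(1,x)$ for some $x\in U$.

\begin{lm}\label{lm:frames}
The open set of frames $g$ such that $[gy]\in U$ for all $y\in Y$ has a path component $\G$ with the following properties.
\begin{enumerate}
\item\label{it:shrink} For every $\gamma\in\mathcal P$, we have $\gamma S_\eta\in\G$ for all small $\eta>0$.
\item\label{it:two} For any distinct points $b\in U$ and $x\in\RP^n$, there is $g\in\G$ with $[gy_1]=b$ and $[gy_*]=x$.
\end{enumerate}
\end{lm}
\begin{proof}
The map $\gamma\mapsto\gamma y_1$ makes $\mathcal P$ a bundle with connected fibers over the connected cone on $U$. So $\mathcal P$ is path connected. For $\gamma$ in a compact subset of $\mathcal P$ and all sufficiently small $\eta$, the frame $\gamma S_\eta$ takes every point $[y]$, $y\in Y$, into $U$. Applying this to paths in $\mathcal P$ proves~\ref{it:shrink}. Since $\dim V\ge3$, there is $\gamma\in\mathcal P$ with $\gamma y_1=(1,b)$ and $[\gamma y_*]=x$. Then $g=\gamma S_\eta$ satisfies~\ref{it:two} for small $\eta$.
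\end{proof}

An \textbf{ordinary block} with frame $g$ is a sequence of $K$ distinct points whose $r$th member lies in $O(g,y_r)$. A \textbf{special block} is defined in the same way, except that the first point lies in $O(g,y_*)$.

\subsection{Blocks in sets of positive density}
\begin{lm}\label{lm:bulk}
For every $\theta>0$ there exist a finite set $\B\subset\G$ and a neighborhood $\N_1$ of $\mu$ with the following property. If $k$ is large and $p$ is a configuration of $k$ distinct points with $\mu_p\in\N_1$, then any subset of $p$ with at least $\theta k$ points contains an ordinary block with frame in $\B$.
\end{lm}
\begin{proof}
Let $\mathcal C$ be the compact set of positive measures $\nu\le\mu$ of mass at least $\theta$. Each $\nu\in\mathcal C$ has a density. Choose a Lebesgue density point $x\in U$ of the set where this density is positive. Let $g$ be the frame acting on the chart by $z\mapsto x+\eta z$. By Lemma~\ref{lm:frames}\ref{it:shrink}, we have $g\in\G$ for small $\eta$. The box $O(g,y_r)$ contains $x+\eta O_r$, where $O_r\subset\R^n$ is a non-empty bounded open set independent of $\eta$. By the choice of $x$, all $K$ boxes have positive $\nu$-measure when $\eta$ is small.

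For $g\in\G$ and $a>0$, the condition that $\nu(O(g,y_r))>a$ for all $r\le K$ is open in $\nu$. By compactness, there are a finite set $\B$ and $a>0$ such that the open set
\[
\mathcal O=\{\nu\;:\;\text{there is }g\in\B\text{ with }\nu(O(g,y_r))>a\text{ for all }r\le K\}
\]
contains $\mathcal C$. There is a neighborhood $\N_1$ of $\mu$ such that $\mathcal O$ contains every positive measure $\nu'$ of mass at least $\theta$ with $\nu'\le\mu'$ for some $\mu'\in\N_1$. Indeed, otherwise a subsequence of counterexamples would converge to an element of $\mathcal C\setminus\mathcal O$.

Apply this to the part of $\mu_p$ carried by the given subset. For some $g\in\B$, each of the $K$ boxes contains more than $ak$ points of the subset. If $ak\ge K$, we can choose distinct points from them.
\end{proof}

\subsection{Placing all the points}
\begin{prop}\label{prop:place}
There exist a finite set $\mathcal F\subset\G$ and a neighborhood $\N$ of $\mu$ with the following property. Let $(d,k)$ be admissible with $k$ large, and let $p$ be a configuration of $k$ distinct points with $\mu_p\in\N$. Then there are a chain of degree $d$, frames $g_0,\ldots,g_m\in\mathcal F$, and an indexing of $p$ by the slots, such that $\|g_{j-1}^{-1}g_j-I\|<\delta$ and $p_r\in O(g_{j(r)},\hat y_r)$ for all $j$ and $r$.
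\end{prop}
\begin{proof}
We first make choices that do not depend on $p$. Fix $\bar g\in\G$. Let $1\le r\le K$. By Lemma~\ref{lm:frames}\ref{it:two} and the compactness of $\RP^n$, there is a finite set $\A_r\subset\G$ such that
\begin{equation}\label{eq:absorb}
[gy_1]\in O(\bar g,y_r)\quad\text{for all }g\in\A_r,\qquad\bigcup_{g\in\A_r}O(g,y_*)=\RP^n.
\end{equation}
Consider the open sets
\begin{equation}\label{eq:sets}
O(g,y_1)\cap O(\bar g,y_r),\quad O(g,y_2),\ \ldots,\ O(g,y_K),\qquad 1\le r\le K,\quad g\in\A_r.
\end{equation}
They all meet $U$, so their measures exceed some $\kappa>0$. Put
\[
L=K\sum_r|\A_r|,\qquad\theta=\frac{\kappa}{2L},
\]
and take $\B$ and $\N_1$ from Lemma~\ref{lm:bulk}. Since $\G$ is path connected, there is a sequence $f_0,\ldots,f_J\in\G$ with $\|f_{j-1}^{-1}f_j-I\|<\delta$ such that $\bar g$ and all elements of $\B$ and of the $\A_r$ occur among $f_1,\ldots,f_J$. Let $\mathcal F=\{f_0,\ldots,f_J\}$. Choose $\N\subset\N_1$ so that every measure in $\N$ gives mass greater than $\kappa$ to the sets~\eqref{eq:sets}, and mass greater than a fixed positive number to the boxes $O(f,y)$ with $f\in\mathcal F$ and $y\in Y$.

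Now let $p$ be given. Take the root whose degree $d_0$ is congruent to $d$ modulo $6(n-1)$. Then $k\equiv k_0\pmod K$. We divide $p$ into $k_0$ points for the root and a collection of disjoint blocks, in four steps.

\emph{Step 1.} For each slot of the root, with model vector $y$, choose a point in $O(f_0,y)$. For each $j=1,\ldots,J$, choose an ordinary block with frame $f_j$. This uses a bounded number of points, so for large $k$ they can be chosen distinct.

\emph{Step 2.} For each $r$ and each $g\in\A_r$, reserve $\lceil\theta k\rceil$ ordinary blocks with frame $g$ whose first point lies in $O(\bar g,y_r)$. Steps~1 and~2 together use at most $\kappa k/2+O(1)$ points, while each of the sets~\eqref{eq:sets} contains more than $\kappa k$ points. So the blocks can be chosen one after another from unused points.

\emph{Step 3.} Among the remaining points, choose a maximal family of disjoint ordinary blocks with frames in $\B$. By Lemma~\ref{lm:bulk}, fewer than $\theta k$ points are left over. Their number is divisible by $K$.

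\emph{Step 4.} Divide the leftover points into groups of $K$, and treat each group $x_1,\ldots,x_K$ as follows. For each $r$, use~\eqref{eq:absorb} to find $g\in\A_r$ with $x_r\in O(g,y_*)$. Take a block reserved for $r$ and $g$ that has not yet been altered; one exists because there are fewer than $\theta k$ groups. Replace its first point $z_r$ by $x_r$. The result is a special block with frame $g$. Since $z_r\in O(\bar g,y_r)$, the released points $z_1,\ldots,z_K$ form an ordinary block with frame $\bar g$.

Every point now belongs to the root or to exactly one block. List the root first, with frame $f_0$, and then the $J$ blocks of Step~1 in order. Insert each of the other blocks after a block of Step~1 with the same frame. The list describes the required chain, frames and indexing. The chain has $k$ slots, so its degree is $d$.
\end{proof}

\subsection{Counting the curves}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
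The upper bound is Lemma~\ref{lm:upper}. For the lower bound, take $\mathcal F$ and $\N$ from Proposition~\ref{prop:place}. Given $p$, fix the chain and the frames that it provides. Call an indexing of $p$ by the slots \emph{valid} if $p_r\in O(g_{j(r)},\hat y_r)$ for all $r$. At least one valid indexing exists.

Define the color of a point to be the set of boxes $O(f,y)$, with $f\in\mathcal F$ and $y\in Y\cup\{y_*\}$, that contain it. The number $\Gamma$ of possible colors does not depend on $p$ or $k$. Let $k_1,\ldots,k_\Gamma$ be the numbers of points of $p$ of each color. Permuting points of the same color preserves validity. So the number of valid indexings is at least
\[
k_1!\cdots k_\Gamma!\;\ge\;\frac{k!}{\Gamma^k}.
\]

By Proposition~\ref{prop:glue}, each valid indexing gives a real curve through $p$, together with one of $2^k$ cyclic orders of the slots. By Definition~\ref{dfn:generic}\ref{it:g2}, the curve determines the cyclic order of the points of $p$ on the real circle of its normalization, up to reversal. So the curve and the order of the slots together determine the indexing up to $2k$ possibilities. Therefore
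\[
R_d(p)\ge\frac{k!}{2k\cdot2^k\,\Gamma^k}\ge\frac{k!}{(4\Gamma)^k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
The law $\mu$ has a density, so by Lemma~\ref{lm:generic} the configuration is almost surely generic. The neighborhood $\N$ contains one defined by the integrals of finitely many continuous functions. By Hoeffding's inequality, the probability that $\mu_p\notin\N$ decays exponentially in $k$. This gives the first assertion. The second follows from the Borel--Cantelli lemma, Stirling's formula, and $k=\frac{n+1}{n-1}d+O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spaced}]
If the assertion is false, there is a sequence of generic $a$-spaced configurations with $k\to\infty$ and $(R_d(p)/k!)^{1/k}\to0$. After passing to a subsequence, $\mu_p$ converges to a measure $\mu$. The two spacing conditions bound the $\mu$-measure of every ball above and below by fixed multiples of its volume. So $\mu$ has a density that is bounded away from $0$ and $\infty$. It is therefore diffuse, with $U=\R^n$. This contradicts Theorem~\ref{thm:main}.
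\end{proof}

\section{Open Gromov--Witten invariants}
Let $n\ge3$ be odd and $(X,L)=(\CP^n,\RP^n)$, with the standard complex structure. We recall what we need from~\cite{ST2}. The operations $\q_{k,l}$ pull back forms to moduli spaces of disks and push the product forward to $L$. A pair $(\gamma_W,b)$, with $\gamma_W$ a closed representative of $\Gamma_W$ and $|b|=1$, is a bounding pair if
\begin{equation}\label{eq:MC}
\sum_{k,l\ge0}\frac1{l!}\,\q_{k,l}(b^{\otimes k};\gamma_W^{\otimes l})=c\cdot1
\end{equation}
for an element $c$ of degree $2$ in the augmentation ideal of the coefficient ring. The chain $b$ is point-like if $\int_Lb=s$. By~\cite[Theorems 1 and 8]{ST2}, any bounding pair over $W$ with $b$ point-like computes the same invariants. By~\cite[Section 4.4]{ST2}, the invariant $\ogw_{d,k}$ is $k!$ times the coefficient of $T^ds^k$, when the interior variables are set to zero, in
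\begin{equation}\label{eq:Omega}
(-1)^n\sum_{j\ge1}\frac1j\,\big\langle\q_{j-1,0}(b^{\otimes j-1}),b\big\rangle.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Invariant representatives $\gamma_W$ exist by averaging over $\SO(n+1)$. This connected group acts on the moduli spaces, preserving their orientations and commuting with the evaluation maps. So, for $b=s\bar b$, the coefficients of the left side of~\eqref{eq:MC} are invariant forms on $\RP^n$. The group $\SO(n)$ fixes no non-zero vector in $\bigwedge^j\R^n$ for $0<j<n$. Hence an invariant form is a linear combination of $1$ and $\bar b$.

The left side of~\eqref{eq:MC} has total degree $2$. The variables $T^d$ and $s$ have the even degrees $(n+1)d$ and $1-n$. The interior variables also have even degree, because $W$ is spanned by the powers of the symplectic form and one further class of degree $n+1$. So only forms of even degree occur, and the left side is a multiple of $1$. The multiple lies in the augmentation ideal, since $\q_{0,0}$ has no term of zero energy. This proves~\ref{it:bc}.

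Substituting $b=s\bar b$ in~\eqref{eq:Omega} gives
\[
\ogw_{d,k}=\pm(k-1)!\int_{\M_{k,0}(d)}\bigwedge_{j=0}^{k-1}evb_j^*\,\bar b=\pm(k-1)!\int_{(\RP^n)^k}\deg_p(evb)\,dp,
\]
with signs that depend only on $n$ and $k$. Here $\deg_p(evb)$ is the signed number of preimages of a regular value $p$, and the second equality is the area formula. The measure $dp$ is invariant under permutations. So we may replace $(k-1)!\deg_p(evb)$ by the sum of $\deg_{\sigma p}(evb)$ over all permutations $\sigma$ that fix the first point.

Suppose $p$ is generic. The double of a stable disk through $p$ is a real stable map of degree $d$ through $p$. By Definition~\ref{dfn:generic}, the disk is one of the two halves of a real curve counted by $R_d(p)$. Conversely, each such half is a preimage of $\sigma p$ for exactly one $\sigma$. So the sum is $2w_d(p)$. This proves~\ref{it:mean}.
\end{proof}

\end{document}
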